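\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
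\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Admissible representations distinguished by the symplectic group]
{On admissible representations of $GL_{2n}(\rr)$ distinguished by the symplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for an irreducible admissible representation of $GL_{2n}(\rr)$ to be distinguished by $Sp_{2n}(\rr)$. Nothing is assumed about unitarity or the infinitesimal character. The Langlands parameter must have the form $\phi\oplus\nu\phi$, and finitely many explicit cycles must vanish in the local intersection cohomology of orbit closures on a dual flag variety. We also attach a distinguished representation to every irreducible component of an elementary variety of parameters. Both results come from an identification of the symplectic period with a Shalika period of sheaves on the dual side.
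\end{abstract}
\maketitle

\section{Introduction}

Let $G=GL_{2n}(\rr)$ and let $H=Sp_{2n}(\rr)$. By a representation of $G$ we mean a smooth admissible Fr\'echet representation of moderate growth and finite length.

\begin{definition}
We say that a representation of $G$ is $H$-distinguished when it carries a non-zero continuous $H$-invariant linear form.
\end{definition}

The subject of this paper is the classification of the irreducible $H$-distinguished representations. Let us recall what is known.

Over a $p$-adic field the problem goes back to Heumos and Rallis \cite{HR}. Offen and Sayag proved in \cite{OS} that products of twists of the Speh representations $U(\delta,2m)$ are distinguished, and in \cite{OS2,OS3} that there are no other unitary examples. The unitary case over $\rr$ and $\cc$ was settled in \cite{GOSS,AOS}, with a second proof of existence in \cite{GSS}. Uniqueness of the invariant form over $\rr$ is proved in \cite{AS}.

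These results depend on the fact that an irreducible unitary representation is fully induced from Speh representations. A general irreducible representation is only a quotient of an induced one, and it must be decided whether a period descends to the quotient. In the $p$-adic case Mitra, Offen and Sayag did this for ladder representations \cite{MOS}. They also proposed a combinatorial hypothesis which would imply that the Langlands parameter of a distinguished representation is of \emph{Speh type}, that is, of the form $\phi\oplus\nu\phi$ with $\nu=|\det|$. For recent progress on it see \cite{Sha}. Shtotland \cite{Sht} gave a criterion in terms of perverse sheaves for $p$-adic representations with an Iwahori fixed vector. We know of no classification over $\rr$ in the literature that goes beyond the unitary dual.

Here we treat all irreducible representations of $GL_{2n}(\rr)$. We prove that Speh type is necessary, and we determine the remaining obstruction.

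\section{Main Results}\label{main}

We first recall the Langlands classification in the form of \cite{ABV}. A \emph{parameter} is a triple $\phi=(W,\theta,F)$. Here $W$ is a finite dimensional complex vector space and $\theta\in GL(W)$ is semisimple. For each coset $a+\zz\subset\cc$, the spaces $F^{a+j}$, $j\in\zz$, form a finite decreasing filtration of $\ker(\theta^2-e^{2\pi ia})$. The multiset $\mu$ of jumps of $F$ is the infinitesimal character.

The indecomposable parameters are lines and planes. The line with jump $a$ and $\theta=(-1)^\epsilon e^{\pi ia}$ stands for $\nu^a\sgn^\epsilon$. The plane with jumps $a\ne b$, in which the line of the filtration is not $\theta$-stable, stands for the essentially square integrable representation of $GL_2(\rr)$ with infinitesimal character $\{a,b\}$. We write $L(\phi)$ for the irreducible representation with parameter $\phi$, and put
$$
\nu\phi=(W,-\theta,F^{\bullet-1}),\qquad \phi^\sharp=\phi\oplus\nu\phi=(V,\Theta,F^\sharp).
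$$

Let $\dim W=n$. Let $\e$ be the commutant of $\theta^2$ in $\End W$, and write $\e=\e_0\oplus\e_1$, where $\e_0$ commutes and $\e_1$ anticommutes with $\theta$. Put $G_\theta=\e^\times$ and $K_\theta=\e_0^\times$. The filtrations with jumps $\mu$ form a flag variety $X_\mu$ of $G_\theta$, and $\phi$ is the same as a $K_\theta$-orbit $O_\phi\subset X_\mu$. All stabilizers are connected. We write $\phi<\phi'$ if $O_\phi\subset\overline{O}_{\phi'}\setminus O_{\phi'}$, and $IC_\phi$ for the intersection complex of $\overline O_\phi$. For $k\in\zz$ let
$$
F^k\e=\{A\in\e: AF^a\subset F^{a+k}\text{ for all }a\},\qquad C_k(\phi)=\e_{k\bmod 2}\cap F^k\e .
$$
The dimension $c_k(\phi)$ of $C_k(\phi)$ is the order of the pole of $L(s,\phi\otimes\phi^\vee)$ at $s=k$. Under the trace pairing $(F^k\e)^\perp=F^{1-k}\e$. Hence $C_1(\phi)$ is the conormal space of $O_\phi$. Also $C_0(\phi)=\End\phi$.

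The parameter $\phi^\sharp$ is an orbit of $K=K_\Theta$ on $X_\lambda$, where $\lambda=\mu\cup(\mu+1)$. We write endomorphisms of $V=W\oplus W$ as block matrices and set $n(u)=\mat1u01$, $m(z,b)=\mat10z{1+b}$. Define
$$
\Sh=\{n(u)F^\sharp: u\in\e,\ F\in X_\mu\},\qquad
\Gamma_\phi=\{n(u)F^\sharp:u\in\e_1,\ F\in O_\phi\}.
$$
Then $\Sh$ is a vector bundle over $X_\mu$ with fibre $\e/F^1\e$. It carries the function $f=\tr u$, which vanishes on $\Gamma_\phi$. Since $n(\e_1)\subset K$, we have $\Gamma_\phi\subset O_{\phi^\sharp}$.

Let $\overline\Gamma_\phi$ be the closure in $\Sh$. As in \cite{BBFGK}, its fundamental class can be lifted to intersection homology. To do so, take its strict transform in a $K$-equivariant resolution of $\overline O_{\phi^\sharp}$ and project to the summand $IC_{\phi^\sharp}$. We fix such a lift
$$
\xi_\phi\in H^*_{K_\theta}(\overline\Gamma_\phi,\,i^!IC_{\phi^\sharp}).
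$$
Throughout, $i$ denotes the evident inclusion.

Choose subspaces $E_k\subset\e_{k\bmod2}$ dual to $C_k(\phi)$, for $k=0,1,2$. The conormal space of $O_{\phi^\sharp}$ at $F^\sharp$ is $\mat{C_1}{C_2}{C_0}{C_1}$. Therefore
\begin{equation}\label{slice}
\Sigma=E_2\times E_1\times E_0\times E_1\ni(z,b,u,X)\mapsto m(z,b)\,n(u)\,(e^XF)^\sharp
\end{equation}
is, near $0$, a transversal slice to $O_{\phi^\sharp}$ in $X_\lambda$. Likewise $\Sigma'=\{z=b=0\}$ is a slice to $\Gamma_\phi$ in $\Sh$. For $\phi'>\phi$, restrict $\xi_{\phi'}$ to $\Sigma'$ and push it forward to $\Sigma$. This gives a class
$$
\eta(\phi,\phi')\in IH^{2j}(\overline O_{\phi'^\sharp})_{F^\sharp},\qquad j=c_1(\phi)-c_1(\phi')+c_2(\phi)-c_2(\phi'),
$$
in local intersection cohomology. It is the class of the cycle $\overline\Gamma_{\phi'}\cap\Sigma'$. The following theorem, which is our main result, holds for any choice of lifts and slices.

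\begin{theorem}\label{class}
An irreducible representation of $G$ is $H$-distinguished if and only if it is $L(\phi^\sharp)$ for a parameter $\phi$ such that $\eta(\phi,\phi')=0$ for all $\phi'>\phi$.
\end{theorem}

The next theorem decides this condition by linear algebra in many cases. Consider the variety
$$
\mathcal Y=\{(F,A)\in X_\mu\times\e_0: A\in F^2\e\}.
$$
Its part $Y_\phi$ over $O_\phi$ is a vector bundle with fibre $C_2(\phi)$.

\begin{theorem}\label{comp}
\begin{enumerate}
\item If $\overline Y_\phi$ is an irreducible component of $\mathcal Y$, then $L(\phi^\sharp)$ is $H$-distinguished.
\item If $c_2(\phi')=c_2(\phi)$ for some $\phi'>\phi$, then $L(\phi^\sharp)$ is not $H$-distinguished.
\end{enumerate}
\end{theorem}

In case (2) we have $Y_\phi\subset\overline Y_{\phi'}$, so (2) is a partial converse of (1). We do not know whether the full converse holds. In particular, our complete criterion is the geometric one of Theorem \ref{class}, and we do not claim a combinatorial rule.

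\begin{corollary}\label{cor}
The representation $L(\phi^\sharp)$ is $H$-distinguished in each of the following cases.
\begin{enumerate}
\item $c_1(\phi)-c_2(\phi)\le c_1(\phi')-c_2(\phi')$ for all $\phi'>\phi$.
\item $\phi$ has no one dimensional summand, and no two entries of $\mu$ differ by $1$.
\item $[A,C_{-1}(\phi)]=C_1(\phi)$ for some $A\in C_2(\phi)$.
\end{enumerate}
\end{corollary}

Case (3) contains the real form of the theorem of Offen and Sayag (see Remark \ref{unitary}). Speh type alone is not sufficient. For example, if $\phi=1\oplus\nu^k\sgn^\epsilon$ with $k$ a positive integer, then Theorem \ref{comp} shows that $L(\phi^\sharp)$ is distinguished exactly when $k+\epsilon$ is even.

Both theorems come from a computation of the period on all projective modules at once. For a Harish-Chandra module $M$ put $\Phi(M)=M/\h M$. For a $K$-equivariant complex $\F$ on $X_\lambda$ put
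$$
\Phi_\theta(\F)=H^*_{K_\theta}\big(\Sh,\,R\Gamma_{\{\re f\ge0\}}\,i^!\F\big).
$$
In \S\ref{koszul} we match the projective cover $P(\psi)$ of $L(\psi)$ with $IC_\psi$, by an equivalence of categories.

\begin{theorem}\label{dual}
If the infinitesimal character $\lambda$ of $\psi$ is not of the form $\mu\cup(\mu+1)$, then $\Phi(P(\psi))=0$. Otherwise there is an isomorphism of functors
$$
\Phi(P(\psi))\simeq\bigoplus_\theta\widehat\Phi_\theta(IC_\psi).
$$
The sum is over the conjugacy classes of $\theta$ for which $\theta\oplus-\theta$ is conjugate to the automorphism $\Theta$ of $\psi$. The hat denotes completion with respect to the grading.
\end{theorem}

The variety $\Sh$ is an orbit of the Shalika group. Theorem \ref{dual} is thus an archimedean case of the duality between the symplectic and Shalika periods predicted by Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV} (see also \cite{BFT}). The closest earlier work is \cite{Sht}, which realizes this duality for the Iwahori--Hecke module of the $p$-adic symmetric space.

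Our proof is local. We compute both sides of Theorem \ref{dual} at one very singular infinitesimal character. We then show that each side is recovered from that case by the same formula, \eqref{satrep} and \eqref{satgeo}. On the real side this uses the quaternionic form $GL_n(\mathbb H)$, in the spirit of Flensted-Jensen's duality \cite{FJ}. In \S\ref{cycles} we show that the classes $\xi_\phi$ generate the period, which gives Theorem \ref{class}. In \S\ref{vanishing} we find $\mathcal Y$ as a critical locus and deduce Theorem \ref{comp} from the perversity of vanishing cycles.

\section{Projective modules and intersection cohomology}\label{koszul}

The result of this section is a case of Soergel's conjecture \cite{So2}. For quasi-split groups and regular integral infinitesimal character it is due to Bezrukavnikov and Vilonen \cite{BV} (see also \cite{LR}). We need all infinitesimal characters, so we include a proof by Soergel's method.

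Let $N=2n$ and $O=O(N)$. Let $\g=\mathfrak o\oplus\p$ be the complexified Cartan decomposition and $Z$ the center of $U(\g)$. We consider the infinitesimal characters $\lambda$ with a prescribed number of entries in each coset of $\zz$. We list the entries coset by coset, each in decreasing order, and let $W_\lambda\subset\mathfrak S_N$ be the stabilizer. Fix a regular one $\lambda_r$, and one $\lambda_s$ that is constant on each coset, both with weakly decreasing real parts.

Put $R=\cc[[x_1,\dots,x_N]]$. The completion of $Z$ at $\lambda$ is $Z_\lambda=R^{W_\lambda}$, with maximal ideal $\m_\lambda$. Let $\mathcal M_\lambda$ be the category of finitely generated $(Z_\lambda\otimes_ZU(\g),O)$-modules and $\mathcal P_\lambda$ its subcategory of projectives. For a finite dimensional representation $\tau$ of $O$ put $P_\tau=U(\g)\otimes_{U(\mathfrak o)}\tau$. Then
\begin{equation}\label{ptau}
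Z_\lambda\otimes_ZP_\tau\simeq\bigoplus_\psi P(\psi)^{\oplus\dim\Hom_O(\tau,L(\psi))}.
\end{equation}

We use the following properties of translation functors \cite{So1,BG}. Let $W_\lambda\subset W_{\lambda'}$. The functors $T_\lambda^{\lambda'}:\mathcal M_\lambda\to\mathcal M_{\lambda'}$ and $T^\lambda_{\lambda'}$ are exact, biadjoint, transitive and $Z_{\lambda'}$-linear. There is a $Z_\lambda$-linear isomorphism $T_\lambda^{\lambda'}T^\lambda_{\lambda'}\simeq Z_\lambda\otimes_{Z_{\lambda'}}(\cdot)$. Multiplication by some non-zero element of $Z_\lambda$ factors through $T^\lambda_{\lambda'}T_\lambda^{\lambda'}$. For arbitrary $\lambda,\lambda'$ we put $T_\lambda^{\lambda'}=T_{\lambda''}^{\lambda'}T_\lambda^{\lambda''}$, where $W_{\lambda''}=W_\lambda\cap W_{\lambda'}$.

Let $\mathcal D_\lambda$ be the category of finite sums of shifts of the $IC_\psi$ with infinitesimal character $\lambda$, with morphisms $\prod_j\Ext^j_K$. There are no morphisms between different classes of $\Theta$. This category is linear over the completion of $H^*_{G_\Theta}(X_\lambda)$, which is $Z_\lambda$. We write $H_K$ for $H^*_K(\mathrm{pt})$.

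\begin{proposition}\label{soergel}
There are $Z_\lambda$-linear equivalences $\mathcal P_\lambda\simeq\mathcal D_\lambda$ that take $P(\psi)$ to $IC_\psi$. If $W_\lambda\subset W_{\lambda'}$ and $p:X_\lambda\to X_{\lambda'}$ is the projection, then $T_\lambda^{\lambda'}$ and $T_{\lambda'}^\lambda$ correspond to $p_*$ and $p^!$.
\end{proposition}

\begin{proof}
\emph{Step 1: principal series.} Let $M\subset O$ be the diagonal subgroup. By \cite{KR}, $\Hom_O(\tau',P_\tau)$ is free over $Z$ of rank $\dim\Hom_M(\tau',\tau)$.

Let $\chi=(\nu^{a_j}\sgn^{\epsilon_j})_j$ have weakly decreasing $\re a_j$, and let $q$ of the $\epsilon_j$ be odd. The lowest $O$-type $\tau=\wedge^q\cc^N$ occurs once in $\chi_1\times\cdots\times\chi_N$ and generates it. The action on this $O$-type identifies $\End P_\tau$ with the $\mathfrak S_{N-q}\times\mathfrak S_q$-invariant polynomials in the $a_j$. Indeed, on symbols it is the restriction of $(S(\p)\otimes\End\tau)^O$ to diagonal matrices. This is injective, and its image contains the power sums of the $q$ variables, which come from the action of $X^k$ on $\wedge^q$ as a derivation.

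Consider the deformation $I(\chi)=\chi_1\nu^{x_1}\times\cdots\times\chi_N\nu^{x_N}$ over $R$. The map $P_\tau\otimes_{\End P_\tau}R\to I(\chi)$ is onto by Nakayama's lemma. It is bijective, since on each $O$-type both sides are free of the same rank. Thus $I(\chi)$ is projective and $\End P(\chi)=R^{\mathrm{Stab}(\chi)}$.

At $\lambda_s$ all parameters are sums of characters. Their projective covers admit no morphisms between one another, because their generic fibres have no common constituent. Hence $\mathcal M_{\lambda_s}$ is the product over $\Theta$ of the categories of finitely generated $\widehat H_K$-modules. So $T=T_\lambda^{\lambda_s}$ defines a functor $\V$ from $\mathcal M_\lambda$ to modules over $\prod_\Theta\widehat H_K\otimes_{Z_{\lambda_s}}Z_\lambda$.

\emph{Step 2: $\V$ is fully faithful on $\mathcal P_\lambda$.} Let $P,P'$ be projective and let $T^*$ be the adjoint of $T$. The module $\gr(P_\tau/\m_\lambda P_\tau)$ is free over the ring of the nilpotent cone of $\p$, a complete intersection \cite{KR}. So every non-zero submodule of $P'/\m_\lambda P'$ has maximal Gelfand--Kirillov dimension, and is therefore not killed by $T$ \cite{V1}.

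It follows that the unit $P'\to T^*TP'$ is injective modulo $\m_{\lambda_s}$. It is then injective, with cokernel torsion free over $Z_{\lambda_s}$. A module $X$ with $TX=0$ is torsion, so $\Hom(X,P')=\Ext^1(X,P')=0$.

Now $\Hom(\V P,\V P')=\Hom(\tilde P,P')$, where $\tilde P$ is the largest quotient of $T^*TP$ on which the two actions of $Z_\lambda$ agree. The counit $\tilde P\to P$ becomes an isomorphism after applying $T$. Hence $\Hom(\tilde P,P')=\Hom(P,P')$.

\emph{Step 3: $H^*_K$ is fully faithful on $\mathcal D_\lambda$.} Call a complex \emph{basic} if it is obtained by functors $p_*,p^!$ from the constant sheaf on a closed orbit in $X_{\lambda_r}$. Every $IC_\psi$ is a summand of a basic complex up to shift, and its stalks and costalks satisfy parity vanishing \cite{LV}. By adjunction, $\Ext^*_K(\F,\G)$ is then free over $H_K$ for $\F,\G\in\mathcal D_\lambda$, and so is $H^*_K(\F)$.

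We may replace $K$ by a maximal torus. We are comparing reflexive modules, so we may also localize at a prime of height one. By the localization theorem we may then replace $X_\lambda$ by the fixed locus of a subtorus of codimension at most one, and $\F,\G$ by their hyperbolic restrictions. These are semisimple \cite{Br}. The fixed locus is a disjoint union of points and lines, which are separated by the action of $H^*_{G_\Theta}(X_\lambda)$. On a line the simple objects are the constant sheaf and two skyscrapers, and for them the claim is immediate.

\emph{Step 4: comparison.} Closed orbits in $X_{\lambda_r}$ correspond to tuples $\chi$. The functor $T$ takes $I(\chi)$ to the deformed principal series at $\lambda_s$ with the same eigenvalues of $\Theta$. Thus $\V I(\chi)=R$, which is also the completed cohomology of the closed orbit. On both sides the two functors in the statement become restriction and extension of scalars between $Z_\lambda$ and $Z_{\lambda'}$. So basic objects correspond, and $\mathcal D_\lambda$ embeds fully in $\mathcal P_\lambda$. The two categories have equally many indecomposable objects, so they are equivalent.

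By Vogan's character duality \cite{V2,ABV}, the multiplicity of $P(\psi)$ in a basic projective equals that of $IC_\psi$ in the corresponding basic complex. Each $\overline O_\psi\subset X_{\lambda_r}$ is the support of a basic complex, so by induction $P(\psi)$ corresponds to $IC_\psi$ at $\lambda_r$. The general case follows on applying $T_\lambda^{\lambda_r}$ and $p^!$.
\end{proof}

\section{The symplectic period on projective modules}\label{real}

Write $\g=\h\oplus\q$ and take $H\cap O=U(n)$. Then $\p\cap\q$ is $\mathfrak{gl}_n(\cc)$ with the adjoint action. By the Poincar\'e--Birkhoff--Witt theorem,
\begin{equation}\label{symbol}
\gr\Phi(P_\tau)=(S(\p\cap\q)\otimes\tau)^{U(n)}.
\end{equation}

We have $\Phi(M)=Q\otimes_{U(\g)}M$, where $Q=U(\g)/\h U(\g)$. This is a projective right $(\g,H_\cc)$-module, and $\Hom(Q,X)=X^H$. Its endomorphism ring is the ring $D=\cc[t_1,\dots,t_n]^{\mathfrak S_n}$ of invariant differential operators. The map $Z\to D$ is dual to $t\mapsto t\cup(t+1)$ and is surjective. This proves the first assertion of Theorem \ref{dual}.

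From now on $\lambda=\mu\cup(\mu+1)$. Write $Q_\mu$ and $D_\mu=Z_\lambda/J$ for the completions. By \eqref{symbol} and Kostant's separation of variables, $\Phi(P_\tau)$ is free over $D$ of rank $\dim\tau^{SO(2)^n}$. Hence $\Phi(P)$ is free over $D_\mu$ for $P\in\mathcal P_\lambda$.

Let $\mu_0$ be obtained from $\mu$ by lowering every entry to the smallest entry in its coset. Put $\lambda_0=\mu_0\cup(\mu_0+1)$, $Q_0=Q_{\mu_0}$ and $D_0=D_{\mu_0}$. For each $\theta$ there is a single parameter $\phi_\theta$ with infinitesimal character $\mu_0$. The representation $L(\phi_\theta^\sharp)$ is a product of $n$ characters of $GL_2(\rr)$, since this product is irreducible \cite{V3}. These representations are our building blocks. By Step 1, $\End P(\phi_\theta^\sharp)=\widehat H_{K_\theta\times K_\theta}$. This agrees with the identification coming from Proposition \ref{soergel}, because $\widehat H_K$ and $Z_{\lambda_0}$ generate its field of fractions.

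\begin{lemma}\label{blockrep}
We have $\Phi(P(\phi_\theta^\sharp))\simeq\widehat H_{K_\theta}$, with $\widehat H_{K_\theta\times K_\theta}$ acting by restriction to the diagonal. For all other $\psi$ with infinitesimal character $\lambda_0$, $\Phi(P(\psi))=0$.
\end{lemma}

\begin{proof}
A generic product of $n$ characters of $GL_2(\rr)$ is irreducible and $H$-distinguished \cite{vdB}. Let $\tau$ be its lowest $O$-type. Its parameter then lies in the support of the $\End P_\tau$-module $\Phi(P_\tau)$. So the support of $\Phi(P(\phi_\theta^\sharp))$ contains the diagonal, and its rank over $D_0$ is at least the rank $d_\theta$ of $\widehat H_{K_\theta}$.

The number $d_\theta$ also counts the choices of $n$ signs that give $\phi_\theta$. By Frobenius reciprocity, for every $\tau$,
$$
\dim\tau^{SO(2)^n}=\sum_\theta d_\theta\dim\Hom_O(\tau,L(\phi_\theta^\sharp)).
$$
Comparing with \eqref{ptau}, we see that these ranks are exactly $d_\theta$ and that all other ranks are zero. Thus $\Phi(P(\phi_\theta^\sharp))$ is a maximal Cohen--Macaulay module of rank one over the regular local ring $\widehat H_{K_\theta}$. Hence it is free.
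\end{proof}

We pass from $\mu$ to $\mu_0$ by a sequence of moves. Choose a coset on which $\mu$ is not constant. Let $b$ be the largest entry in it and $r$ its multiplicity. A \emph{move} first lowers $r$ entries of $\lambda$ from $b$ to $b-1$, and then lowers the $r$ entries $b+1$ to $b$. Its effect on $\mu$ is to replace each $b$ by $b-1$. Let $\T$ be the composite of the corresponding translation functors, from $\lambda$ to $\lambda_0$, and let $\T^*$ be its adjoint. We use the same notation for right modules, so that $X\otimes\T M=\T^*X\otimes M$.

Right $(\g,H_\cc)$-modules of finite length are Harish-Chandra modules of $GL_n(\mathbb H)$. Its standard modules are induced from irreducible representations of $(\mathbb H^\times)^n$. They are indexed by the groupings of the infinitesimal character into $n$ pairs $(a,b)$ with $b-a\in\zz_{>0}$. By \cite{Ko}, $\overline Q=Q_\mu/\m_\lambda Q_\mu$ is the spherical standard module, with pairs $(\mu_j,\mu_j+1)$. At $\lambda_0$ there is just one grouping. So there $X\mapsto X^H$ is an equivalence with finitely generated $D_0$-modules.

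\begin{lemma}\label{TQ}
The module $\T\overline Q$ is irreducible, and $\T Q_\mu\simeq D_\mu\otimes_{D_0}Q_0$.
\end{lemma}

\begin{proof}
In the Grothendieck group, a translation that lowers $r$ entries equal to $b$ takes a standard module to the sum over all choices of these entries. Terms containing a pair $(a,a)$ are zero. In the first half of a move only one choice survives, namely the one that changes the pairs $(b,b+1)$ to $(b-1,b+1)$. The second half changes them to $(b-1,b)$. This proves the first claim.

By exactness $(\T Q_\mu)^H$ is flat over $D_\mu$, and so it is free of rank one. The ring $D_0$ acts on it by the natural inclusion, since $Z_{\lambda_s}$ maps onto $D_0$.
\end{proof}

For a $Z_\lambda$-module $M$, let $M[J]$ be the submodule annihilated by $J$.

\begin{proposition}\label{proprep}
For $P\in\mathcal P_\lambda$ there is a natural isomorphism
\begin{equation}\label{satrep}
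\Phi(P)\simeq\Phi(\T P)[J],
\end{equation}
where $Z_\lambda$ acts on the right hand side through $P$.
\end{proposition}

\begin{proof}
By Lemma \ref{TQ}, $\Hom(Q_\mu,\T^*Q_0)=\Hom_{D_0}(D_\mu,D_0)$, which is free of rank one over $D_\mu$. Let $\alpha:Q_\mu\to\T^*Q_0$ be a generator. It is bijective on $H$-invariants. Every morphism $\T Q_\mu\to Q_0$ factors through $\T\alpha$, so $\T\alpha$ is split injective. It induces a natural map $\alpha_P:\Phi(P)\to\Phi(\T P)$ of free $D_0$-modules.

{\bf Claim 1:} $\alpha_P$ is injective modulo the maximal ideal of $D_0$.

The kernel is a functor on $\mathcal P_\lambda$. It vanishes on the image of $\T^*$, because $\T\alpha$ is split. Suppose that it is non-zero. Then $\Phi/\m_\lambda\Phi$ has a simple subfunctor $\Hom(\cdot,\pi)^*$, with $\pi$ irreducible and $\T\pi=0$.

For a finite dimensional $O$-stable subspace $\sigma\subset U(\g)$ with basis $u_j$, define $g_\sigma:P_\tau\to P_{\sigma^*\otimes\tau}$ by $v\mapsto\sum u_j\otimes(u_j^*\otimes v)$. Then $\sigma\pi=0$ if and only if $g_\sigma$ acts by zero on $\Hom(\cdot,\pi)^*$ for all $\tau$. It follows that $\Ann\pi\supset\Ann\overline Q$. Hence $\Ann\pi\supset\Ann L$ for some composition factor $L$ of $\overline Q$.

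Next take $\sigma=\Ann\pi\cap U_d(\g)$ and apply $g_\sigma$ to a non-zero element of the subfunctor. By \eqref{symbol}, the symbol of this element is a non-zero $\tau$-valued function on the nilpotent cone of $\mathfrak{gl}_n$. This cone is reduced and irreducible, so the degree $d$ symbols of the $u_j$ vanish on it. Thus the associated variety of $\Ann\pi$ contains the nilpotent orbit of Jordan type $(n,n)$.

On the other hand, $\gr\overline Q$ is the ring of the nilpotent cone of $\q$. This cone is reduced and irreducible, and its generic element has type $(n,n)$ \cite{KR}. So $\overline Q$ has a unique composition factor of maximal Gelfand--Kirillov dimension, and that factor must be $L$. The primitive ideals $\Ann L\subset\Ann\pi$ have the same associated variety and are therefore equal.

The module $\T\overline Q$ has maximal dimension by Lemma \ref{TQ}, and $\T$ does not increase dimension. So $\T L\ne0$. Whether $\T$ kills a module depends only on its annihilator. The condition is the same for left and right modules, as transposition fixes every primitive ideal. Hence $\T\pi\neq0$, a contradiction.

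{\bf Claim 2:} The cokernel of $\alpha$ is annihilated by some $z\in Z_\lambda\setminus J$.

This cokernel has no $H$-invariants. For some finite dimensional $E$ it is therefore a quotient of the completion of $X_0$, where $X_0$ is the quotient of $E\otimes_{U(\h)}U(\g)$ by the submodule generated by its invariants. Choose $t$ with entries pairwise incongruent modulo $\zz$. The only irreducible module with infinitesimal character $t\cup(t+1)$ is spherical, so the fibre of $X_0$ there is zero. The generating $H$-isotypic components of $X_0$ are finite over $Z$. Nakayama's lemma gives $z\in Z$ that kills $X_0$ and does not vanish at $t\cup(t+1)$.

By Claim 1, $\alpha_P$ is injective and its cokernel is free over $D_0$. The image of $\Phi(\T P)[J]$ in this cokernel is annihilated by $J+zZ_\lambda$, and hence by a non-zero element of $D_0$. So this image is zero.
\end{proof}

\section{The Shalika period on the dual side}\label{shalika}

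We now prove the analogues of Lemma \ref{blockrep} and Proposition \ref{proprep} for $\Phi_\theta$. Since $\diag(t,1)\in K$, the complex $i^!\F$ is conic along the fibres of $\Sh$. On conic complexes the Fourier--Sato transform agrees with the Fourier transform of $D$-modules \cite{Bry}. Therefore
$$
\Phi_\theta(\F)=H^*_{K_\theta}(X_\lambda,\F\otimes^!\mathcal W_\mu),\qquad \mathcal W_\mu=i_*e^f,
$$
where $e^f$ is the exponential $D$-module on $\Sh$. We normalize it so that its costalks lie in degree $0$.

\begin{lemma}\label{rank}
Let $\mathfrak a$ be a product of matrix algebras and $f$ a non-degenerate trace on it. Let $\G$ be a simple $\mathfrak a^\times\times\mathfrak a^\times$-equivariant perverse sheaf on $\mathfrak a$. Then $H^*(\mathfrak a,R\Gamma_{\{\re f\ge0\}}\G)=0$ unless $\G$ is the skyscraper at $0$.
\end{lemma}

\begin{proof}
Up to shift, this is the stalk at $1$ of the Fourier transform of $\G$, which is again simple and equivariant. The orbit of $1$ is open and has connected stabilizer. So the stalk is non-zero only if the transform is constant.
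\end{proof}

At $\lambda_0$ the variety $\Sh\simeq\e$ is open in $X_{\lambda_0}$, and $IC_\psi|_\Sh$ is pulled back from $\e_0$. Lemma \ref{rank} gives
\begin{equation}\label{blockgeo}
\Phi_\theta(IC_{\phi_\theta^\sharp})\simeq H_{K_\theta},\qquad \Phi_\theta(IC_\psi)=0\quad(\psi\ne\phi_\theta^\sharp).
\end{equation}
Here $H_{K_\theta\times K_\theta}$ acts by restriction to the diagonal.

Let $S=\{n(u)\diag(g,g):u\in\e,\ g\in G_\theta\}$ be the Shalika group, with its character $\tr u$. Then $K\cap S=n(\e_1)K_\theta$. We describe the orbits of these groups on an arbitrary flag variety $X_{\lambda'}$ of $V$.

A filtration of $V$ induces filtrations of $W\oplus0$ and of $V/(W\oplus0)$. Choose a basis $w_j$ of $W$ that splits both, and a filtered section of the quotient map. After moving by some $n(u)$, the filtration is split by the vectors $(w_j,0)$ and $(0,w_j)$, say of degrees $a_j$ and $b_j$. So the $S$-orbits are indexed by the multisets of ordered pairs $(a_j,b_j)$. If the filtration is $\Theta$-stable, we may take the $w_j$ to be eigenvectors of $\theta$ and $u\in\e_1$. So $K\cap S$ has finitely many orbits on $\Theta$-stable filtrations.

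In both cases the stabilizers have rank $n$, and they are connected, being unit groups of algebras. An $S$-orbit is called \emph{relevant} if $\tr u$ vanishes on its stabilizers. This means that $b_j-a_j\ge1$ for all $j$.

Call a complex $\K$ on $X_{\lambda'}$ \emph{even} if it is equivariant for $S$ and the character $e^{\tr u}$, and its costalks lie in even degrees. The costalks at irrelevant orbits are then zero. Put $\Phi_\K(\F)=H^*_{K_\theta}(X_{\lambda'},\F\otimes^!\K)$.

\begin{lemma}\label{even}
The functors $p_*$ and $p^!$ preserve even complexes. For $\F\in\mathcal D_{\lambda'}$ and $\K$ even, $\Phi_\K(\F)$ is free over $H_{K_\theta}$. A distinguished triangle of even complexes gives a short exact sequence.
\end{lemma}

\begin{proof}
The case of $p^!$ is clear. An even complex is an iterated extension of even shifts of $*$-extensions of the exponential modules on relevant orbits. For such an extension, the costalk of its image under $p_*$ at a relevant point is zero or the Borel--Moore homology of a quotient of two stabilizers. These groups are connected and of equal rank, so the homology is even.

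By the projection formula, it suffices to prove the remaining claims when $\F$ is the dualizing sheaf of a closed $K$-orbit in $X_{\lambda_r}$. This orbit consists of $\Theta$-stable flags. Stratify it by $K\cap S$-orbits. Each stratum contributes even shifts of $H_B$, with $B$ a connected subgroup of maximal rank. These modules are even and free over $H_{K_\theta}$. So all connecting maps vanish.
\end{proof}

\begin{proposition}\label{propgeo}
For $\F\in\mathcal D_\lambda$ there is a natural isomorphism, up to shift,
\begin{equation}\label{satgeo}
\Phi_\theta(\F)\simeq\Phi_\theta(\T\F)[J].
\end{equation}
Here $J$ stands for its homogeneous counterpart in $H^*_{G_\Theta}(X_\lambda)$.
\end{proposition}

\begin{proof}
We have $\Phi_\theta(\T\F)=\Phi_\K(\F)$, where $\K=\T^*\mathcal W_{\mu_0}$ is even.

We claim that the costalk of $\K$ at a point $x\in\Sh$ is one dimensional. Consider the first half of the first move. It replaces the step of $x$ of index $b$ by a subspace of codimension $r$, and the possible choices form a Grassmannian. The new filtration is relevant only if the lowered entries come from the pairs $(b,b+1)$. This happens when the subspace is complementary to $\gr^b(W\oplus0)$ in $\gr^bV$. Such subspaces form an affine space, which is one orbit of the stabilizer of $x$. In the second half of the move there is no choice. So a move does not change the dimension of the costalk, and the claim follows by induction.

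The set $\{\sum(b_j-a_j)\le n\}$ is closed, because the dimensions of the intersections of a filtration with $W\oplus0$ are upper semicontinuous. Its only relevant orbit is $\Sh$. So there is a triangle $\mathcal W_\mu[2d]\to\K\to\K'$, where $\K'$ is even and has zero costalks on $\Sh$. By Lemma \ref{even} we get an exact sequence
$$
0\to\Phi_\theta(\F)[2d]\to\Phi_\theta(\T\F)\to\Phi_{\K'}(\F)\to0 .
$$
Its last term is filtered by free $H_{K_\theta}$-modules attached to the other relevant orbits.

On the module attached to the orbit with pairs $(a_j,b_j)$, the ring $H^*_{G_\Theta}(X_\lambda)$ acts through the equivariant cohomology of that orbit. This is a subring of $\cc[t_1,\dots,t_n]$, and the variable $t_j$ is placed at the levels $a_j$ and $b_j$. The image of $J$ is zero if and only if $b_j=a_j+1$ for all $j$. So $J$ kills the first term. For every other orbit the image of $J$ contains a non-zero element. This element divides a non-zero element of $H_{G_\theta}$, and therefore acts injectively. Thus $\Phi_{\K'}(\F)[J]=0$.
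\end{proof}

\begin{proof}[Proof of Theorem \ref{dual}]
At $\lambda_0$ compare Lemma \ref{blockrep} with \eqref{blockgeo}. The orbits $O_{\phi_\theta^\sharp}$ are closed and pairwise disjoint, so there are no morphisms between their intersection complexes. Hence the two functors are isomorphic at $\lambda_0$. The general case follows from \eqref{satrep} and \eqref{satgeo}.
\end{proof}

\section{Cycles that generate the period}\label{cycles}

By automatic continuity \cite{vdBD}, the space of continuous $H$-invariant forms on $L(\psi)$ is dual to the value of $\Phi$ on its Harish-Chandra module. Put
$$
\mathrm{Rad}_\theta(\psi)=\sum_{\psi'}\Ext^{>0}_K(IC_{\psi'},IC_\psi)\cdot\Phi_\theta(IC_{\psi'}).
$$
Since $\Phi$ is right exact, Theorem \ref{dual} gives
\begin{equation}\label{top}
\Hom_H(L(\psi),\cc)^*\simeq\bigoplus_\theta\Phi_\theta(IC_\psi)/\mathrm{Rad}_\theta(\psi).
\end{equation}
As $f$ vanishes on $\overline\Gamma_\phi$, we may regard $\xi_\phi$ as an element of $\Phi_\theta(IC_{\phi^\sharp})$.

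We need a contraction of the slice \eqref{slice}. Decompose $\phi$ into indecomposables, and call the average real part of the jumps of a summand its slope. An element of $C_k(\phi)$ shifts both $F$ and $\theta F$ by $k$. So its non-zero components raise the slope by at least $k$. For $k=0$, a non-zero component that preserves the slope is an isomorphism.

Let $\gamma$ be a cocharacter of $\Aut\phi$ whose weight on a summand is a strictly increasing function of the slope. Its weights on $C_1(\phi)$, on $C_2(\phi)$ and on the radical of $C_0(\phi)$ are positive. The weight zero part $\mathfrak a$ of $C_0(\phi)$ is a product of matrix algebras. Choose the $E_k$ to be $\gamma$-stable, with $\mathfrak a\subset E_0$.

With this choice $X$ and $b$ are nilpotent, so \eqref{slice} is an algebraic map on all of $\Sigma$. It is everywhere transversal to the $K$-orbits, because a combination of $\gamma^{-1}$ and $\diag(t,1)$ contracts $\Sigma$ to $0$. The cocharacter $\gamma^{-1}$ alone contracts $\Sigma$ onto $\mathfrak a$ and preserves $f=\tr u$. By Braden's theorem \cite{Br},
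\begin{equation}\label{pure}
\text{the $*$- and $!$-restrictions of $\F|_\Sigma$ to $\mathfrak a$ are semisimple}
\end{equation}
for $\F\in\mathcal D_\lambda$. These restrictions are equivariant for $\mathfrak a^\times\times\mathfrak a^\times\subset K$.

\begin{proposition}\label{generate}
For $\F\in\mathcal D_\lambda$, the space $\Phi_\theta(\F)$ is spanned by the elements $g\xi_\phi$, where $O_\phi\subset X_\mu$ and $g\in\Ext^*_K(IC_{\phi^\sharp},\F)$.
\end{proposition}

\begin{proof}
Stratify $\Sh$ by the preimages of the orbits $O_\phi$. The class $g\xi_\phi$ is supported over $\overline O_\phi$. By induction on supports, it suffices to show that these classes span the contribution of the stratum over $O_\phi$.

The $!$-restriction of $\F$ to the fibre $\e/F^1\e$ is invariant under translation by $\e_1$. It descends to a complex $\G$ on $\e/(F^1\e+\e_1)\simeq E_0$. The contribution of the stratum is $H^*_{\Aut\phi}(E_0,\G\otimes^!e^f)$, up to shift.

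By parity vanishing, $\Ext^*_K(IC_{\phi^\sharp},\F)$ maps onto $H^*_K(O_{\phi^\sharp},i^!\F)$, which is free over $H_{\Aut\phi^\sharp}$. Let $n_\delta$ be the multiplicity of an indecomposable $\delta$ in $\phi$. The reductive parts of $\Aut\phi$ and $\Aut\phi^\sharp$ are $\prod GL(n_\delta)$ and $\prod GL(n_\delta+n_{\nu^{-1}\delta})$. The restriction $H_{\Aut\phi^\sharp}\to H_{\Aut\phi}$ is unitriangular on power sums, so it is onto. Thus the classes $g\xi_\phi$ fill the image of the equivariant costalk of $\G$ at $0$.

It remains to show that this costalk maps onto $H^*_{\Aut\phi}(E_0,\G\otimes^!e^f)$. By the Leray--Hirsch theorem we may forget the equivariance. The Fourier transform of $\G$ lives on $C_0(\phi)$, and it is constant on the open set of units, by equivariance under $\Aut\phi\times1$. The fibres of $C_0(\phi)\to\mathfrak a$ over units are affine spaces inside this open set. The Fourier transform exchanges $!$-restriction to $\mathfrak a$ with direct image along this projection. Therefore
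$$
H^*(\mathfrak a,i^!\G\otimes^!e^f)\to H^*(E_0,\G\otimes^!e^f)
$$
is an isomorphism. By \eqref{pure} and Lemma \ref{rank}, the left hand side comes entirely from skyscraper summands at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
If $\psi$ is not of Speh type, then $\Phi_\theta(IC_\psi)=\mathrm{Rad}_\theta(\psi)$ for all $\theta$ by Proposition \ref{generate}. So $L(\psi)$ is not distinguished.

Let $\psi=\phi^\sharp$. Then $\phi$ is determined by $\psi$, and only its own $\theta$ can contribute to \eqref{top}. Forget supports and equivariance, restrict to $\Sigma'$ and push forward to $\Sigma$. By transversality this defines a map
$$
\ell:\Phi_\theta(\F)\to H^*(\F)_{F^\sharp},
$$
natural in $\F$. It takes $\xi_\phi$ to a generator of the one dimensional stalk of $IC_\psi$. It takes $\xi_{\phi'}$ to $\eta(\phi,\phi')$ if $\phi'>\phi$, and to $0$ if $\phi'\not\ge\phi$.

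Suppose that all $\eta(\phi,\phi')$ vanish. By Proposition \ref{generate}, $\ell$ vanishes on $\mathrm{Rad}_\theta(\psi)$. Since $\ell(\xi_\phi)\ne0$, the representation $L(\psi)$ is distinguished.

Conversely, suppose that $\eta(\phi,\phi')\ne0$. By parity vanishing, every linear form on the stalk of $IC_{\phi'^\sharp}$ at $F^\sharp$ is induced by some $g\in\Ext^{>0}_K(IC_{\phi'^\sharp},IC_\psi)$. So $\ell$ is non-zero on $\mathrm{Rad}_\theta(\psi)$. The proof of Proposition \ref{generate} shows that for $\F=IC_\psi$ only the $\xi_{\phi''}$ with $\phi''^\sharp\le\psi$ are needed. Hence $\Phi_\theta(IC_\psi)=\cc\xi_\phi+(\mathrm{Rad}_\theta(\psi)\cap\ker\ell)$. It follows that $\mathrm{Rad}_\theta(\psi)$ is everything, and $L(\psi)$ is not distinguished.
\end{proof}

\section{Vanishing cycles and irreducible components}\label{vanishing}

We start with a local remark.

\begin{lemma}\label{morse}
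Let $h$ be a holomorphic function on a manifold $\mathcal Z$ that vanishes on a closed submanifold $\mathcal Z_0$. Suppose that $dh$, as a section of the conormal bundle of $\mathcal Z_0$, has a transverse zero at $x$. Then the fundamental class of $\mathcal Z_0$ is non-zero in $(R\Gamma_{\{\re h\ge0\}}\omega_{\mathcal Z})_x$.
\end{lemma}

\begin{proof}
Write $h=\sum_{j=1}^rp_jq_j$, where the $p_j$ cut out $\mathcal Z_0$. By transversality the $p_j,q_j$ are part of a coordinate system. In these coordinates, the cone $\{\re h\ge0\}$ retracts properly onto a maximal real subspace on which $\re h$ is positive. The subspace $\{p=0\}$ projects isomorphically onto it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
(1) Let $\mathcal T$ be a neighborhood of $\{z=b=0\}$ in the space of quadruples $(z,b,x,A)\in\e_0\times\e_1\times\Sh\times\e_0$. Put
$$
\rho(z,b,x,A)=m(z,b)x\in X_\lambda,\qquad h(z,b,x,A)=f(x)+\tr(Az).
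$$
The matrices $\mat00zb$ span a complement of $\mathrm{Lie}\,K+\mathrm{Lie}\,S$. So we may assume that $K\times\mathcal T\to X_\lambda$ is smooth. Define
$$
\Psi(\F)=R\Gamma_{\{\re h\ge0\}}(\rho^!\F)|_{h=0}.
$$
Up to a fixed shift, this functor takes $K$-equivariant perverse sheaves to perverse sheaves. Its support lies in the set where $dh=\rho^*y$ for a covector $y$ conormal to a $K$-orbit \cite[\S\S 8.6, 10.3]{KS}.

We compute this set. Under the trace pairing, $y$ is a matrix in $\mat{\e_1}{\e_0}{\e_0}{\e_1}$ that shifts the filtration $m(z,b)x$ by $1$. Differentiating in $A$ gives $z=0$. Differentiating along $n(\e)$ gives $y_{21}=1+b$. As $y_{21}\in\e_0$, this forces $b=0$. The remaining directions give $y_{11}+y_{22}=0$, $y_{22}=0$ and $y_{12}=A$. So $y=\mat0A10$. This matrix shifts $x$ by $1$ if and only if $x=F^\sharp$ and $A\in F^2\e$. Thus $\Psi(\F)$ is supported on $\mathcal Y$.

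Let $\mathbf y=(F,A)$ be a general point of $Y_\phi$. Since $\overline Y_\phi$ is a component, each $\Psi(IC_\psi)$ is near $\mathbf y$ a local system on $Y_\phi$. It is placed in a degree that does not depend on $\psi$. So morphisms of positive degree act by zero on the stalks at $\mathbf y$.

On $\{z=b=0\}=\Sh\times\e_0$ we have $h=f$. Pulling back to this subvariety and pushing forward to $\mathcal T$ gives a natural map $\Phi_\theta(\F)\to H^*\Psi(\F)_{\mathbf y}$. We have just seen that it kills $\mathrm{Rad}_\theta(\phi^\sharp)$. By \eqref{top}, it remains to show that it does not kill $\xi_\phi$.

Near $\mathbf y$, the image of $\xi_\phi$ is the class of $\mathcal Z_0=\Gamma_\phi\times\e_0$ in the manifold $\mathcal Z=\rho^{-1}(O_{\phi^\sharp})$. A vector $\mat cu0c$ is tangent to $O_{\phi^\sharp}$ at $F^\sharp$ only if $c\in\e_0+F^0\e$ and $u\in\e_1+F^1\e$. It is then tangent to $\Gamma_\phi$. So $(dz,db)$ is injective on the normal bundle of $\mathcal Z_0$ in $\mathcal Z$.

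For $v\in\e_1$, the covector
$$
n(v)\mat0A10n(-v)=\mat v{A-v^2}1{-v}
$$
is conormal to $O_{\phi^\sharp}$ at $n(v)F^\sharp$. Its pull back is $df+\tr((A-v^2)dz)-\tr(v\,db)$, and this vanishes on $T\mathcal Z$. At the point $(0,0,n(v)F^\sharp,A')$ we therefore have
\begin{equation}\label{dh}
dh|_{T\mathcal Z}=\tr((A'-A+v^2)\,dz)+\tr(v\,db).
\end{equation}
This vanishes at $(A',v)=(A,0)$, and its derivative in $(A',v)$ maps onto the conormal space. Lemma \ref{morse} completes the proof of (1).

(2) We show that $\eta(\phi,\phi')\ne0$, using the $\gamma$-stable slice. Put $\F=IC_{\phi'^\sharp}|_\Sigma$. The map $\ell$ factors through
$$
H^*(\Sigma,R\Gamma_{\{\re f\ge0\}}\F)\to H^*(\Sigma,\F).
$$
The contraction by $\gamma^{-1}$ identifies this map with the same map for the $*$-restriction of $\F$ to $\mathfrak a$. By \eqref{pure} and Lemma \ref{rank}, it is injective. So it suffices to find a point of $\Sigma$ at which $\xi_{\phi'}$ has non-zero germ in $R\Gamma_{\{\re f\ge0\}}\F$.

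Take the point $(0,0,0,X)$ with $X$ small and $F'=e^XF\in O_{\phi'}$. Let $\mathcal Z$ be the preimage of $O_{\phi'^\sharp}$ in $\Sigma$, and $\mathcal Z_0$ the preimage of $\Gamma_{\phi'}$ in $\Sigma'$. As before, $(dz,db)$ is injective on the normal space. The $z$-component of a tangent vector to $\mathcal Z$ is orthogonal to $C_2(\phi')$. By hypothesis this space has the dimension of $C_2(\phi)$, so it is dual to $E_2$ for small $X$. Hence $db$ alone is injective on the normal space.

The points $n(v)F'^\sharp$ lie in $\mathcal Z_0$ for $v\in\e_1\cap(E_0+F'^1\e)$. This intersection is transverse and equals $C_1(\phi)$ at $X=0$. So it is dual to $E_1$ for small $X$. By \eqref{dh} with $A=A'=0$, the section $df$ has a transverse zero at our point. Lemma \ref{morse} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\dim Y_\phi=\dim X_\mu-c_1(\phi)+c_2(\phi)$, which gives (1).

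In case (2), $F^1\e=F^2\e$ at every point of $X_\mu$. So $c_2-c_1$ is the trace of $\mathrm{Ad}\,\theta$ on $F^1\e\cap\mathrm{Ad}\,\theta(F^1\e)$. Only pairs of one dimensional summands contribute to this trace. Work in one coset of $\zz$, where $\theta$ has eigenvalues $\pm\zeta$. Let $s_a$ be the number of lines with jump $a$ and eigenvalue $\zeta$, minus the number with eigenvalue $-\zeta$. The hypothesis on $\phi$ gives $\sum s_a=0$ on all of $X_\mu$. The trace is then $\sum_{a<b}s_as_b=-\frac12\sum s_a^2$. It is zero at $\phi$ and nowhere positive, so (1) applies.

In case (3), let a tangent vector to $\mathcal Y$ at $(F,A)$ project to the vector given by $X\in\e$. Then $[X,A]\in\e_0+F^2\e=C_{-1}(\phi)^\perp$. So $X$ is orthogonal to $[A,C_{-1}(\phi)]=C_1(\phi)$, and it is tangent to $O_\phi$. Thus $\mathcal Y$ and $Y_\phi$ have the same tangent space at $(F,A)$, and $\overline Y_\phi$ is a component.
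\end{proof}

\begin{remark}\label{unitary}
Let $\pi=\nu^{\alpha_1}U(\delta_1,2m_1)\times\cdots\times\nu^{\alpha_t}U(\delta_t,2m_t)$ be irreducible and unitary, with $|\alpha_j|<\frac12$. Then $\pi=L(\phi^\sharp)$, where $\phi=\bigoplus_j\sigma_j\otimes S_j$. Here $\sigma_j$ is the parameter of $\nu^{\alpha_j-1/2}\delta_j$, and $S_j$ is the $m_j$-dimensional representation of $\mathfrak{sl}_2$, with its weight $k$ space read as $\nu^k$. The raising operator $A$ lies in $C_2(\phi)$. The slopes of the $\sigma_j$ differ by less than $1$, so $C_1(\phi)$ involves only weights $k\ge1$ of $\Hom(S_j,S_{j'})$. For such $k$, $\mathrm{ad}\,A$ maps weight $k-2$ onto weight $k$. So Corollary \ref{cor}(3) applies, and we recover the symplectic case of \cite{GOSS}.
\end{remark}

\end{document}
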